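\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\tc}{\mathrm{tc}}
\newcommand{\cat}{{}^\frown}
\newcommand{\rest}{\mathbin{\upharpoonright}}

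\title{Determinacy and universally Baire sets\\ above a Reinhardt cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schlutzenberg proved that a Reinhardt cardinal implies Projective Determinacy in every set-generic extension. We prove, with no form of choice, that it implies $\AD^{L(\R)}$ in every set-generic extension, that forcing cannot change the theory of $L(\R)$, and that $M_\omega^\#(X)$ exists and is fully iterable for every transitive $X$. These results follow from two general transfer theorems. Let $\lambda$ be the least rank-Berkeley cardinal. Every $\lambda$-iteration strategy with hull condensation for a countable premouse extends to trees of all lengths. After a small forcing, which is trivial if $V_\lambda$ satisfies Choice, every ${<}\lambda$-universally Baire set is universally Baire. The proofs use no core model theory.
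\end{abstract}

\section{Introduction}

We work in $\ZF$ unless stated otherwise. A Reinhardt cardinal is the critical point of an elementary $j:V\to V$, where $j$ is allowed in Separation and Collection. An uncountable cardinal $\lambda$ is \emph{rank-Berkeley} if for all $\alpha<\lambda\le\beta$ there is an elementary $k:V_\beta\to V_\beta$ with $\alpha<\crit(k)<\lambda$. The supremum of the critical sequence of a Reinhardt embedding is rank-Berkeley \cite[\S2.2]{G2}. We use only this first-order consequence.

\paragraph{Previous results.}
The universe below the least rank-Berkeley cardinal $\lambda$ is accessible to standard methods. Woodin showed how to force Choice there while keeping many supercompact cardinals \cite{W}. This gives determinacy and generic absoluteness for forcings in $V_\lambda$. Assuming $\mathsf{DC}$, Goldberg obtained the consistency of $\ZFC+I_0$ \cite{G1}.

These arguments say nothing about larger sets or larger forcings. For example, an elementary $V_{\lambda+2}\to V_{\lambda+2}$ can exist in a model of the form $L(X)$ \cite{S2}, and collapsing $X$ then destroys even analytic determinacy. A Reinhardt cardinal does give a proper class of measurable cardinals \cite{G2}, but it is not known to give any Woodin cardinal above $\lambda$. The question is how much of its strength is present throughout the universe.

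To my knowledge the best answer so far is that of Schlutzenberg \cite{S1}. By a core model induction he showed that $M_n^\#(X)$ exists and is fully iterable for all transitive $X$ and all $n<\omega$, so that Projective Determinacy holds in every set-generic extension. The case $n=0$ is also due to Goldberg.

\paragraph{New results.}

\begin{mainthm}\label{A}
Suppose there is a rank-Berkeley cardinal. Let $V[H]$ be any set-generic extension of $V$, possibly trivial. Then:
\begin{enumerate}
\item In $V[H]$, $M_\omega^\#(X)$ exists and is $(0,\Ord)$-iterable for every transitive $X$.
\item $L(\R)^{V[H]}\models\AD$.
\item $L(\R)^V$ and $L(\R)^{V[H]}$ have the same theory, with parameters from $\R^V$.
\end{enumerate}
\end{mainthm}

The model $L(\R)$ plays no special role. The transfer works for the whole universally Baire hierarchy of $V_\lambda$.

\begin{mainthm}\label{B}
Let $\lambda$ be the least rank-Berkeley cardinal. There is a poset $\PP\in V_\lambda$, trivial if $V_\lambda$ satisfies Choice, such that the following holds in every $\PP$-generic extension $V[h]$. Let $A\subseteq\R$ be ${<}\lambda$-universally Baire. Then:
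\begin{enumerate}
\item $A$ is universally Baire, and $A^\#$ exists and is universally Baire.
\item For every $H$ set-generic over $V[h]$ there is an elementary embedding
\[ L(A,\R^{V[h]})\to L(A_H,\R^{V[h][H]}) \]
sending $A$ to $A_H$, and both models satisfy $\AD^+$.
\end{enumerate}
\end{mainthm}

Both theorems rest on the next two, which hold in $V$ itself. ``Condensing'' is a weak form of hull condensation, defined in \S\ref{s:ext}. Theorem~\ref{C} places no smallness assumption on the premouse.

\begin{mainthm}\label{C}
Let $\lambda$ be rank-Berkeley. Every condensing $\lambda$-strategy for a countable premouse, coarse or fine, extends uniquely to a condensing $\Ord$-strategy.
\end{mainthm}

\begin{mainthm}\label{D}
Let $\lambda$ be rank-Berkeley and $\cf(\nu)\ge\lambda$. Then every coherent sequence on $\nu$ has a thread.
\end{mainthm}

Goldberg's ultrafilter theorems yield threads at all sufficiently large regular cardinals \cite{G2}, and at all regular cardinals above $\lambda$ if one assumes $\lambda$-$\mathsf{DC}$ \cite{G1}. A single exceptional cardinal would block the proof of Theorem~\ref{C}. The point of Theorem~\ref{D} is that there are no exceptions, even when no countably complete filter is available.

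These theorems concern direct implication, and we claim no new bound on consistency strength. The method also gives a theorem of $\ZFC$, Corollary~\ref{zfc}.

\paragraph{Sources of the ideas.}
The proof of Theorem~\ref{D} uses Todorcevic's walks \cite{To}. It was suggested by the incompatibility of square with indecomposable ultrafilters; see \cite{LRZ}. Extending strategies by threads and hulls is a device from the core model induction, and \S\ref{s:ext} is a choiceless version of an argument found in Trang--Wilson \cite{TW}. The systems of \S\ref{s:cap} are a variant of Woodin's coarse $\Gamma$-Woodin mice, and \S\ref{s:gen} adapts Woodin's genericity iteration.

\section{Preliminaries}

Reals are elements of $\omega^\omega$. Let $T,U$ be trees on $\omega\times\Ord$. The statements $x\in p[T]$ and $p[T]\cap p[U]=\emptyset$ are absolute between transitive models of $\ZF$. The pair $(T,U)$ is \emph{$\PP$-complementing} if $\PP$ forces $p[T]=\R\setminus p[U]$.

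A set $A$ is \emph{universally Baire} (uB) if for every poset $\PP$ there is a $\PP$-complementing pair with $A=p[T]$. It is \emph{${<}\lambda$-uB} if this holds for all $\PP\in V_\lambda$. For $\PP$-generic $H$, the set $A_H=p[T]^{V[H]}$ does not depend on the pair. We write $A^\#$ for the sharp of $L(A,\R)$.

For any set $a$, the class $\HOD_a$ of sets hereditarily definable from ordinals and the single parameter $a$ is a model of $\ZFC$.

\begin{lemma}\label{basic}
Let $\lambda$ be rank-Berkeley.
\begin{enumerate}
\item[(a)] There are arbitrarily large uncountable regular $\kappa<\lambda$ such that no element of $V_\kappa$ maps cofinally into $\kappa$.
\item[(b)] $\lambda$ remains rank-Berkeley after any forcing in $V_\lambda$.
\item[(c)] If $\lambda$ is least, there is an elementary $k:V_\lambda\to V_\lambda$ with $\lambda=\sup_n k^n(\kappa)$, where $\kappa=\crit(k)$. Moreover $V_\kappa\prec V_\lambda\models\ZF$, and in $V_\lambda$, $\kappa$ is a supercompact limit of supercompact cardinals.
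\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard. For (a), let $\kappa$ be the critical point of some $k:V_\lambda\to V_\lambda$. If $x\in V_\kappa$ and $f:x\to\kappa$, then $k(f)=f$ is bounded in $k(\kappa)$. So $f$ is bounded in $\kappa$.

For (b), let $\beta\ge\lambda$ be a limit ordinal, and let $\theta>\beta$ be a cardinal with $V_\theta$ sufficiently elementary in $V$. An elementary self-embedding of $V_{\theta+\beta+\omega}$ fixes $\theta$ and $\beta$. If its critical point is above the rank of the forcing, it lifts to $V_\theta[h]=V[h]_\theta$. The lift restricts to each $V[h]_{\beta+n}$.

For (c), take $k:V_\theta\to V_\theta$ with $\kappa=\crit(k)<\lambda$ and $V_\theta$ sufficiently elementary. Then $k(\lambda)=\lambda$, so $\lambda'=\sup_nk^n(\kappa)\le\lambda$. If $\lambda'$ were not rank-Berkeley, $k$ would fix the least counterexample $(\alpha,\beta)$. Then $\alpha<\kappa$, and $k\rest V_\beta$ would refute the counterexample. So $\lambda'=\lambda$. The models $V_{k^n(\kappa)}$ form an elementary chain. Restrictions of the powers of $k$ witness that $\kappa$ is supercompact in $V_\lambda$, in the sense of \cite{W}. Hence so is each $k^n(\kappa)$, and the rest follows from $V_\kappa\prec V_\lambda$.
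\end{proof}

\section{Threads}

A \emph{coherent sequence} on a limit ordinal $\nu$ assigns to each limit $\alpha<\nu$ a club $C_\alpha\subseteq\alpha$, so that $C_\beta\cap\alpha=C_\alpha$ whenever $\alpha<\beta$ is a limit point of $C_\beta$. It has a \emph{thread} if there is an unbounded set $Y\subseteq\nu$ of limit ordinals such that $C_\beta\cap\alpha=C_\alpha$ for all $\alpha<\beta$ in $Y$. The thread is then $\bigcup_{\alpha\in Y}C_\alpha$.

\begin{proof}[Proof of Theorem \ref{D}]
Take an elementary $k:V_{\nu+\omega}\to V_{\nu+\omega}$ with $\kappa=\crit(k)<\lambda$. Then $k(\nu)=\nu$ and $\cf(\nu)>\kappa$. An \emph{$\omega$-club} is an unbounded subset of $\nu$ closed under suprema of increasing $\omega$-sequences. Two $\omega$-clubs have unbounded intersection, as one sees by alternately taking the next element of each.

\medskip\noindent\emph{Step 1. If $\cf(\alpha)=\kappa$, then every $f:\nu\to\alpha$ is bounded below $\alpha$ on an $\omega$-club.}

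It suffices to treat $\alpha=\kappa$. The set $k[\nu]$ is an $\omega$-club, and $k(f)(k(\beta))=f(\beta)<\kappa$ for all $\beta<\nu$. So $k(f)$ is bounded below $k(\kappa)$ on an $\omega$-club. Now apply elementarity.

\medskip\noindent\emph{Step 2. Walks.}

Put $C_{\gamma+1}=\{\gamma\}$. For limit $\alpha$ and $\alpha\le\beta<\nu$, define the walk from $\beta$ towards $\alpha$ as follows. Let $\beta_0=\beta$. Stop at $\beta_i$ if $\sup(C_{\beta_i}\cap\alpha)=\alpha$. Otherwise let $\beta_{i+1}=\min(C_{\beta_i}\setminus\alpha)$, so that $\alpha\le\beta_{i+1}<\beta_i$. Let $n(\alpha,\beta)$ be the index at which the walk stops, and let
\[ \ell(\alpha,\beta)=\max\bigl(\{0\}\cup\{\sup(C_{\beta_i}\cap\alpha):i<n(\alpha,\beta)\}\bigr)<\alpha. \]
For limit ordinals $\alpha<\alpha'$ and $\beta\ge\alpha'$ we claim that
\begin{equation}\label{add}
\ell(\alpha',\beta)<\alpha\quad\Longrightarrow\quad n(\alpha,\beta)=n(\alpha',\beta)+n(\alpha,\alpha').
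\end{equation}
Indeed, before the walk towards $\alpha'$ stops, each $C_{\beta_i}\cap\alpha'$ is bounded below $\alpha$. So the two walks from $\beta$ agree up to the point $\gamma$ at which the walk towards $\alpha'$ stops. By coherence $C_\gamma\cap\alpha'=C_{\alpha'}$. Hence the walks from $\gamma$ and from $\alpha'$ towards $\alpha$ either both stop at once or take the same first step. This proves \eqref{add}.

\medskip\noindent\emph{Step 3. Pressing down.}

Let $S=\{\alpha<\nu:\cf(\alpha)=\kappa\}$. For $\alpha\in S$, Step 1 gives a least $\xi(\alpha)<\alpha$ such that $\ell(\alpha,\beta)\le\xi(\alpha)$ for an $\omega$-club of $\beta\geq\alpha$. We claim that for some $\xi$ the set
\[ Y=\{\alpha\in S:\xi(\alpha)\le\xi<\alpha\} \]
is unbounded in $\nu$. Otherwise $u(\xi)=\sup\{\alpha+1:\alpha\in S,\ \xi(\alpha)\le\xi\}$ defines a nondecreasing map $\nu\to\nu$. Define a continuous sequence $\langle\gamma_i:i\le\kappa\rangle$ by $\gamma_0=0$ and $\gamma_{i+1}=\max(u(\gamma_i),\gamma_i+1)$. Since $\cf(\nu)>\kappa$, we have $\gamma_\kappa\in S$. Choose $i<\kappa$ with $\xi(\gamma_\kappa)\le\gamma_i$. Then $\gamma_\kappa<u(\gamma_i)\le\gamma_{i+1}$, a contradiction.

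\medskip\noindent\emph{Step 4. The thread.}

Given $\alpha<\alpha'<\alpha''$ in $Y$, choose $\beta\ge\alpha''$ such that $\ell(\alpha',\beta)$ and $\ell(\alpha'',\beta)$ are both at most $\xi$. Applying \eqref{add} to the three pairs gives
\[ n(\alpha,\alpha'')=n(\alpha,\alpha')+n(\alpha',\alpha''). \]
Thus $\alpha'\mapsto n(\min Y,\alpha')$ is nondecreasing on $Y$. Since $\cf(\nu)>\omega$, it is eventually constant. So $n(\alpha',\alpha'')=0$ for all $\alpha'<\alpha''$ in a tail of $Y$. This says that $\alpha'$ is a limit point of $C_{\alpha''}$, so that tail gives a thread.
\end{proof}

\section{Extending iteration strategies}\label{s:ext}

Fix a countable transitive premouse $M$ and an enumeration $w$ of it. Iteration trees are normal trees on $M$, either fine-structural or coarse as in \S\ref{s:cap}. We regard the models and embeddings of a tree $\T$ as part of $\T$, and write $\tc(\T)$ for the transitive closure of $\{\T\}$. A wellfounded branch is understood to have only finitely many drops.

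The set $\tc(\T)$ has a wellorder uniformly definable from $w$ and $\T$: order the elements of each ultrapower or direct limit by their least representatives. So $w$ and $\T$ belong to an inner model of $\ZFC$, and $\tc(\T)$ is countable if $\T$ has countable length.

A tree $\bar\T$ on $M$ is a \emph{hull} of $\T$ if there is an elementary $\pi:(\tc(\bar\T),\in)\to(\tc(\T),\in)$ that is the identity on $M$. A strategy $\Sigma$ is \emph{condensing} if every hull of a tree by $\Sigma$ is by $\Sigma$. This follows from the usual hull condensation.

\begin{proof}[Proof of Theorem \ref{C}]
We use only Lemma~\ref{basic}(a) and the conclusion of Theorem~\ref{D}. Let $\Sigma$ be a condensing $\lambda$-strategy. Call a tree \emph{correct} if all its countable hulls are by $\Sigma$. Hulls of correct trees are correct.

Let $W$ be an inner model of $\ZFC$ containing $w$ and $\T$, and let $\theta$ be large. Given $X\prec H_\theta^W$ with $w,\T\in X$, let $\T_X$ be the image of $\T$ under the transitive collapse of $X$. We do not require $X\in W$. Then $\T_X$ is a hull of $\T$, and
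\begin{equation}\label{factor}
\text{if $\pi$ witnesses that $\bar\T$ is a hull of $\T$ and $\mathrm{ran}(\pi)\subseteq X$, then $\bar\T$ is a hull of $\T_X$.}
\end{equation}
Since $H_\theta^W$ is wellorderable, each of its countable subsets is contained in a countable such $X$. Therefore $\T$ is correct if and only if $\T_X$ is by $\Sigma$ for all countable $X$, and it suffices to check those $X$ containing a prescribed parameter. This has the following consequences.
\begin{enumerate}
\item[(i)] Initial segments of correct trees are correct. A tree of limit length is correct if its proper initial segments are.
\item[(ii)] A legal one-step extension of a correct tree has a wellfounded last model and is correct. Indeed, its countable collapses are legal extensions of trees by $\Sigma$.
\item[(iii)] A correct $\T$ of limit length has at most one cofinal branch $b$ with $\T\cat b$ correct. To see this, put two candidates into the same $X$.
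\item[(iv)] A tree of length ${<}\lambda$ is correct if and only if it is by $\Sigma$. This follows by induction from (i), (iii) and condensation.
\end{enumerate}
By (iii), a condensing extension of $\Sigma$ is unique. For existence, it remains to show that every correct $\T$ of limit length $\nu$ has a cofinal branch $b$ with $\T\cat b$ correct.

\medskip\noindent\emph{Case 1: $\cf(\nu)\ge\lambda$.}
The branches $[0,\alpha)_\T$, for limit $\alpha<\nu$, form a coherent sequence. By Theorem~\ref{D}, $\T$ has a cofinal branch $b$. It is wellfounded because $\cf(\nu)>\omega$.

Fix a countable hull of $\T\cat b$, with embedding $\pi$. Choose $W$ containing $w$ and $\T\cat b$, a wellorder of $H_\theta^W$, and an uncountable regular $\kappa<\lambda$. For $i<\kappa$ let $X_i$ be the Skolem hull of
\[ \mathrm{ran}(\pi)\cup\{w,\T,b\}\cup\{\sup(X_{i'}\cap\nu):i'<i\}, \]
and let $X=\bigcup_{i<\kappa}X_i$. Then $|X|=\kappa$ and the length of $\T_X$ has cofinality $\kappa$. By (iv), $\T_X$ is by $\Sigma$. Its cofinal branches are clubs, so it has only one. Hence $(\T\cat b)_X$ is by $\Sigma$. By \eqref{factor} and condensation, so is the given countable hull.

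\medskip\noindent\emph{Case 2: $\mu=\cf(\nu)<\lambda$.}
Fix a cofinal $f:\mu\to\nu$ and let $W=\HOD_{(\Sigma,w,\T,f)}$. Choose a cardinal $\rho$ with $\mu\le\rho<\lambda$ such that $\R$ does not map onto $\rho$. By Lemma~\ref{basic}(a), $(2^\rho)^W<\lambda$.

The model $W$ need not contain all countable hulls, so we first cover them inside $W$. Let $b\in W$ be a cofinal wellfounded branch of $\T$. Suppose the real $e$ codes an enumeration of $\tc(\bar\T)$ for some countable hull $\bar\T$ of $\T\cat b$. The embeddings witnessing this are the branches through a tree on the wellordered set $\tc(\T\cat b)$. Let $\pi_e$ be the leftmost one, and put
\[ Z_b=\bigcup_e\mathrm{ran}(\pi_e), \]
where $e$ ranges over all such reals of $V$. The function $b\mapsto Z_b$ is definable from the parameters of $W$, so it belongs to $W$. Since $Z_b$ is an image of $\R\times\omega$, its order type is less than $\rho$.

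In $W$, take $X\prec H_\theta^W$ of size $2^\rho$ and closed under $\rho$-sequences, with $\rho+1\subseteq X$, and containing $w$, $\T$, $f$ and the function $b\mapsto Z_b$. By (iv), $\T_X$ is by $\Sigma$. The branch $\bar b=\Sigma(\T_X)$ belongs to $W$. It is generated in $W$ by a $\mu$-sequence, so it belongs to the transitive collapse of $X$. Let $b\in X$ collapse to $\bar b$.

By elementarity $b$ is a cofinal wellfounded branch of $\T$. Also $Z_b\in X$, so $Z_b\subseteq X$. By \eqref{factor}, every countable hull of $\T\cat b$ is a hull of $\T_X\cat\bar b$, and hence is by $\Sigma$.
\end{proof}

\section{Capturing a universally Baire set}\label{s:cap}

We next attach a condensing strategy to each universally Baire set. This is done in $\ZFC$, using the following results of Martin, Steel and Woodin; see \cite[Chapter 3]{La} and \cite{St1}.

\begin{fact}[$\ZFC$]\label{ub}
Suppose there is a proper class of Woodin cardinals and $B$ is uB.
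\begin{enumerate}
\item[(a)] $B$ has a scale whose sequence of norm relations is uB. Hence uB relations have uB uniformizations.
\item[(b)] $B^\#$ exists and is uB, every set of reals in $L(B,\R)$ is uB, and $L(B,\R)\models\AD^+$.
\item[(c)] $(B^\#)_g=(B_g)^\#$ for all set-generic $g$. So $L(B,\R)$ and $L(B_g,\R^{V[g]})$ satisfy the same statements about $B$, respectively $B_g$, and reals of $V$. If a formula defines $D\subseteq\R$ from $B$ in the first model, it defines $D_g$ from $B_g$ in the second.
\end{enumerate}
\end{fact}

Call a short extender $E$ \emph{suitable} if, for some inaccessible $\nu=\nu(E)$, it has support $V_{\nu+2}$, its ultrapower contains $V_{\nu+2}$, and $\crit(E)<\nu<i_E(\crit(E))$. Our coarse trees use suitable extenders $E_\alpha\in M_\alpha$ with $\nu(E_\alpha)$ strictly increasing. The extender $E_\alpha$ is applied to the earliest $M_\beta$ with $\crit(E_\alpha)<\nu(E_\beta)$. These are plus-two trees in the sense of \cite{MS}. For $\alpha<\beta$, the models $M_\alpha$ and $M_\beta$ have the same $V_{\nu(E_\alpha)+2}$. If $\alpha+1<_\T\beta$, then $\crit(i_{\alpha+1,\beta})\ge\nu(E_\alpha)$.

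For limit $\alpha$ and $Z\subseteq V_\alpha$, say that $\kappa<\alpha$ is \emph{$Z$-strong in $V_\alpha$} if for each $\beta<\alpha$ there is a suitable $E\in V_\alpha$ with critical point $\kappa$ such that $\nu(E)>\beta$ and
\[ i_E(Z\cap V_\kappa)\cap V_\beta=Z\cap V_\beta. \]

\begin{fact}[$\ZFC$; Martin--Steel {\cite[Theorems 3.12 and 2.2]{MS}}]\label{ms}
Let $\pi:N\to V_\theta$ be elementary, with $N$ countable and transitive and $\theta$ inaccessible. Call an iterate $i:N\to M$ \emph{realizable} if $\pi=\sigma\circ i$ for some elementary $\sigma:M\to V_\theta$. Let $\T$ be a countable tree on $N$, whose last model, if any, is not assumed wellfounded.
\begin{enumerate}
\item[(a)] Either $\T$ has a realizable last model, or for some limit $\gamma\le\mathrm{lh}(\T)$ the tree $\T\rest\gamma$ has a cofinal branch with realizable model which is not the branch chosen by $\T$ at $\gamma$.
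\item[(b)] Let $b\neq c$ be cofinal wellfounded branches of $\T$, and let $\alpha=\sup_\xi\nu(E_\xi)$. Then $V_\alpha^{M_b}=V_\alpha^{M_c}$. For every subset $Z$ of this set with $Z\in M_b\cap M_c$, some $\kappa$ is $Z$-strong in it.
\end{enumerate}
\end{fact}

The next definition is made in $\ZF$.

\begin{dfn}
A \emph{system for} $A\subseteq\R$ is a tuple $\N=(N,\delta,Q,\langle T_m,A_m:m<4\rangle)$ with the following properties. The set $N$ is a countable transitive model of $\ZFC$ containing $\delta$, $Q$ and the trees $T_m$. We have $A_0=A$, $A_1=\R\setminus A$, and $p[T_m]\subseteq A_m\subseteq\R$ for all $m$. Finally, $N$ satisfies:
\begin{enumerate}
\item[(W1)] $\delta$ is inaccessible, and $Q$ is a transitive model of $\ZF$ with $V_\delta,T_0,T_1\in Q$;
\item[(W2)] for every $Z\subseteq V_\delta$ in $Q$, some $\kappa$ is $Z$-strong in $V_\delta$;
\item[(W3)] in $Q$, every preorder on a subset of $V_\delta$ forces $p[T_0]\cup p[T_1]=\R$.
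\end{enumerate}
A \emph{tree on $\N$} is a tree on $N$ with $E_\alpha\in i_{0\alpha}(V_\delta^N)$ for all $\alpha$. It is \emph{good} if its models are wellfounded and $p[i_{0\alpha}(T_m)]\subseteq A_m$ for all $\alpha$ and $m$.

The system is \emph{$\gamma$-iterable} if for every good $\T$ of length ${<}\gamma$ the following hold. If $\T$ has successor length, every legal one-step extension of $\T$ is good. If $\T$ has limit length, there is exactly one cofinal branch $b$ with $\T\cat b$ good.
\end{dfn}

The trees $T_2$ and $T_3$ serve only to make good branches unique.

\begin{prop}[$\ZFC$]\label{capture}
If there is a proper class of Woodin cardinals, then every uB set $A$ has an $\Ord$-iterable system.
\end{prop}

\begin{proof}
\emph{A theory operator.} Let $B$ be a uB set coding $A$ together with scales on $A$ and $\R\setminus A$. Let $S_0,S_1$ be the trees of these scales. For countable transitive $X$, let $Q(X)$ be the least transitive model of $\ZF$ having $X,S_0,S_1$ as elements, and let
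\[ t(X)=\{(\varphi,\vec a):\vec a\in X^{<\omega},\ Q(X)\models\varphi[X,S_0,S_1,\vec a]\}. \]
For a surjection $g:\omega\to X$ let $e_g=\{(m,n):g(m)\in g(n)\}$. Let $D$ be the set of all triples $(e_g,\varphi,s)$, for such $X$ and $g$, with $s\in\omega^{<\omega}$ and $(\varphi,g\circ s)\in t(X)$. We regard $D$ as a set of reals. It is definable from $B$ in $L(B,\R)$. By Fact~\ref{ub}, it is uB and its extension to any generic extension has the same definition there.

For limit $\alpha$, let $t_\alpha\subseteq V_\alpha$ be $t(V_\alpha)$ as computed after forcing with $\Col(\omega,V_\alpha)$. By homogeneity $t_\alpha\in V$. Call $\alpha$ \emph{$t$-Woodin} if for every $Z$ definable with parameters over $(V_\alpha,\in,t_\alpha)$, some $\kappa$ is $Z$-strong in $V_\alpha$. Woodin cardinals are $t$-Woodin. Let $\eta$ be the least $t$-Woodin ordinal, and let $\delta<\eta$ be $t_\eta$-strong in $V_\eta$. Then $\delta$ is inaccessible, and the extenders witnessing its strength show that
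\begin{equation}\label{sigma1}
(V_\delta,\in,t_\eta\cap V_\delta)\prec_{\Sigma_1}(V_\eta,\in,t_\eta).
\end{equation}

\medskip\noindent\emph{The model $Q$.} Put $X=V_\eta$. Work in $V[g]$, where $g$ is generic for $\Col(\omega,X)$, and let $S_0$, $S_1$ and $Q^*=Q(X)$ be computed there. Every element of $Q^*$ is definable in $Q^*$ from ordinals, $X,S_0,S_1$ and elements of $X$. Minimizing the ordinals, we see that the set $P$ of elements definable from $X,S_0,S_1$ and elements of $X$ is an elementary submodel. Every $Z\subseteq X$ in $P$ is definable over $(X,\in,t_\eta)$. So $P$, and hence $Q^*$, satisfies that for every $Z\subseteq X$ some $\kappa$ is $Z$-strong in $X$.

The model $Q^*$ is wellorderable in $L(B_g,\R^{V[g]})$, which satisfies $\AD$. So $\mathcal P(X)\cap Q^*$ is countable. Hence any condition of a preorder in $Q^*$ on a subset of $X$ lies in a $Q^*$-generic filter in $V[g]$. Every real of $V[g]$ is in $p[S_0]\cup p[S_1]$. So in $Q^*$ every such preorder forces $p[S_0]\cup p[S_1]=\R$.

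Let $P_0\subseteq P$ consist of the elements definable from $X,S_0,S_1$ and elements of $V_\delta$. Fix formulas $\varphi,\psi$ and $\vec a\in V_\delta$. The assertion that for some $\vec b\in X$ the formula $\psi(\cdot,\vec b)$ defines a witness to $\varphi(\cdot,\vec a)$ is $\Sigma_1$ over $(X,\in,t_\eta)$. So is the assertion that $\psi(\cdot,\vec a)$ holds of some element of $X$. Thus \eqref{sigma1} gives $P_0\prec Q^*$ and $P_0\cap X=V_\delta$.

Let $Q$ be the transitive collapse of $P_0$, and let $T_0,T_1$ be the images of $S_0,S_1$. The image of $X$ is $V_\delta$. These objects are determined by $t_\eta\cap V_\delta$, so they belong to $V$. They satisfy (W1)--(W3). Since $T_m$ embeds into $S_m$, in $V$ we have $p[T_0]\subseteq A$ and $p[T_1]\subseteq\R\setminus A$.

\medskip\noindent\emph{The system.} Return to $V$. Let $A_2=D$ and $A_3=\R\setminus D$, and let $(T_2,T_3)$ be a $\Col(\omega,V_\delta)$-complementing pair for $D$. For a sufficiently large inaccessible $\theta$, the model $V_\theta$ satisfies:
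\begin{enumerate}
\item[($*$)] For each limit $\alpha\le\delta$ there is a set $t$ of pairs $(\varphi,\vec a)$ with $\vec a\in V_\alpha^{<\omega}$, with two properties. First, $\Col(\omega,V_\alpha)$ forces that $(e_g,\varphi,s)$ lies in $p[T_2]$ if $(\varphi,g\circ s)\in t$, and in $p[T_3]$ otherwise. Second, for some $Z$ definable over $(V_\alpha,\in,t)$, no $\kappa$ is $Z$-strong in $V_\alpha$.
\end{enumerate}
Indeed $t=t_\alpha$ works, since $\delta<\eta$. Take an elementary $\pi:N\to V_\theta$ with $N$ countable and transitive and with $\delta$, $Q$ and the $T_m$ in its range. Their preimages, together with the sets $A_m$, form a system $\N$. From now on $\delta,Q,T_m$ denote the preimages. If $i:N\to M$ is realizable, then $M$ is wellfounded and $p[i(T_m)]\subseteq p[\pi(T_m)]\subseteq A_m$.

\medskip\noindent\emph{Countable trees.} Suppose a countable good $\T$ has distinct good cofinal branches $b$ and $c$. Let $\alpha=\sup_\xi\nu(E_\xi)$ and $X=V_\alpha^{M_b}=V_\alpha^{M_c}$. Then $\alpha\le i_b(\delta)$ and $\alpha\le i_c(\delta)$. Let $t^b$ and $t^c$ witness ($*$) at $\alpha$ in $M_b$ and $M_c$. Take $g:\omega\to X$ in $V$ generic over both models. By goodness,
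\[ (\varphi,g\circ s)\in t^b\iff(e_g,\varphi,s)\in D\iff(\varphi,g\circ s)\in t^c. \]
So $t^b=t^c$, and every $Z$ definable over $(X,\in,t^b)$ is in $M_b\cap M_c$. Now Fact~\ref{ms}(b) contradicts ($*$) in $M_b$.

Thus good branches of countable trees are unique. Apply Fact~\ref{ms}(a) to a countable good tree of limit length, or to a one-step extension of a countable good tree. Uniqueness excludes the case $\gamma<\mathrm{lh}(\T)$. So we obtain a good cofinal branch or a good last model, respectively. Hence $\N$ is $\omega_1$-iterable.

\medskip\noindent\emph{Arbitrary trees.} Given a good $\T$, let $g$ be generic for a Levy collapse making $\T$ countable. By Fact~\ref{ub}(c), the system with the sets $(A_m)_g$ is $\omega_1$-iterable in $V[g]$. Choose trees $U_m\in V$ projecting to the complement of $A_m$ in $V$ and to the complement of $(A_m)_g$ in $V[g]$. Goodness says that the models are wellfounded and that $p[i_{0\alpha}(T_m)]\cap p[U_m]=\emptyset$. So it is absolute between $V$ and $V[g]$. This handles one-step extensions. If $\T$ has limit length, its unique good branch in $V[g]$ is definable from parameters in $V$, so it belongs to $V$ by homogeneity.
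\end{proof}

\section{From systems to complementing trees}\label{s:gen}

We return to $\ZF$. Consider infinitary formulas about a real $\dot x$, built from the atomic formulas $s\subseteq\dot x$, for $s\in\omega^{<\omega}$, by negation and disjunctions of sets.

Let $M$ be a model of a good tree on a system $\N$, and write $\delta^M,Q^M,T_m^M$ for the images of $\delta,Q,T_m$. Suppose that in $M$, $E\in V_{\delta^M}$ is suitable and $\Phi\subseteq V_{\crit(E)}$ is a set of formulas. The corresponding \emph{axiom of $M$} is
\[ \bigvee\bigl(i_E(\Phi)\cap V_{\nu(E)}\bigr)\ \longrightarrow\ \bigvee\Phi. \]

\begin{lemma}\label{generic}
If a real $x$ in a generic extension of $V$ satisfies all axioms of $M$, then $x\in p[T_0^M]\cup p[T_1^M]$.
\end{lemma}

\begin{proof}
Drop the superscripts, and compute $V_\delta$ in $M$. Let $\BB\in Q$ be the set of formulas $\varphi\in V_\delta$ such that, over $Q$, $\Col(\omega,V_\delta)$ forces that some real satisfies $\varphi$ and all the axioms. Put $\varphi\le\psi$ if $\varphi\wedge\neg\psi\notin\BB$.

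Let $G_x$ be the set of formulas in $V_\delta$ true of $x$. Collapse $V_\delta$ over a universe containing $x$. Then $\Sigma^1_1$-absoluteness and homogeneity show that $G_x\subseteq\BB$. It follows that $G_x$ is a filter.

Let $\mathcal D\in Q$ be dense in $\BB$. By (W2), take $\kappa$ that is $\mathcal D$-strong in $V_\delta$, and put $\Phi=\mathcal D\cap V_\kappa$. Each $\varphi\in\mathcal D$ belongs to $i_E(\Phi)\cap V_{\nu(E)}$ for some suitable $E$ with critical point $\kappa$. So $\varphi$ and the axioms together imply $\bigvee\Phi$. Thus no member of $\mathcal D$ lies below $\neg\bigvee\Phi$, and by density $\neg\bigvee\Phi\notin\BB$. Hence $x$ satisfies some member of $\Phi$, and $G_x$ meets $\mathcal D$.

So $G_x$ is generic over $Q$, and $x\in Q[G_x]$. Now apply (W3).
\end{proof}

\begin{prop}\label{transfer}
If $\lambda$ is rank-Berkeley and $A$ has a $\lambda$-iterable system $\N$, then $A$ is uB.
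\end{prop}

\begin{proof}
A hull embedding maps each $\bar i_{0\alpha}(T_m)$ into the corresponding tree of the larger iteration. So hulls of good trees are good, and choosing the good branch is a condensing $\lambda$-strategy. Conversely, a tree is good if its countable hulls are, since a witness to $x\in p[i_{0\alpha}(T_m)]$ is contained in a countable hull. By the proof of Theorem~\ref{C}, $\N$ is therefore $\Ord$-iterable.

Fix a poset $\PP$ and an enumeration $w$ of $N$. Let $I$ be the set of pairs $(q,\tau)$ such that $q\in\PP$ forces that $\tau$ is a real, where $\tau\subseteq\{\check a:a\in\omega\times\omega\}\times\PP$. Say that $(q,\tau)$ \emph{violates} an axiom if $q$ forces that $\tau$ does not satisfy it.

Build a good tree $\T$ as follows. At stage $\alpha$, stop if no axiom of $M_\alpha$ is violated. Otherwise choose a violated axiom $(E_\alpha,\Phi_\alpha)$ for which the pair
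\[ \bigl(\nu(E_\alpha),\ i_{E_\alpha}(\crit(E_\alpha))\bigr) \]
is lexicographically least, breaking ties by the canonical wellorder of $M_\alpha$. Let $I_\alpha\subseteq I$ be the nonempty set of all pairs violating this axiom. At limit stages take the good branch.

These moves are legal. Suppose $\beta$ is least such that $\nu(E_\beta)\le\nu=\nu(E_\alpha)$ for some $\alpha<\beta$. The models $M_\beta$, $M_{\alpha+1}$ and $\mathrm{Ult}(M_\alpha,E_\alpha)$ have the same $V_{\nu+\omega}$, and they have the same $V_{\nu+2}$ as $M_\alpha$. So $(E_\beta,\Phi_\beta)$ was a candidate at stage $\alpha$. Moreover $i_{E_\beta}(\crit(E_\beta))<i_{E_\alpha}(\crit(E_\alpha))$, because the latter is an inaccessible above $\nu$ in $\mathrm{Ult}(M_\alpha,E_\alpha)$. This contradicts the choice of $E_\alpha$.

Next we show that the construction stops. Let $W=\HOD_{(w,\N,\PP)}$, and let $\Theta$ be an uncountable regular cardinal of $W$ which, in $V$, does not inject into $\mathcal P(I)$. Suppose the construction reaches $M_\Theta$. Then $\T\rest(\Theta+1)$ and $\langle\Phi_\alpha:\alpha<\Theta\rangle$ belong to $W$, where each $M_\alpha$ with $\alpha<\Theta$ has size less than $\Theta$.

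For $\alpha$ in the club $b=[0,\Theta)_\T$, let $\beta(\alpha)+1$ be the next element of $b$. Then $\Phi_{\beta(\alpha)}\in M_\alpha$ by the agreement of the models. For limit $\alpha$, this set is the image of an element of an earlier model on $b$. By Fodor's lemma in $W$, there is an unbounded $S\subseteq b$ in $W$ such that
\[ i_{\alpha\alpha'}(\Phi_{\beta(\alpha)})=\Phi_{\beta(\alpha')}\qquad\text{for all }\alpha<\alpha'\text{ in }S. \]
Fix such $\alpha<\alpha'$, and write $\beta=\beta(\alpha)$ and $\beta'=\beta(\alpha')$. Since $i_{\beta+1,\alpha'}$ is the identity on $V_{\nu(E_\beta)}^{M_\beta}$,
\[ i_{E_\beta}(\Phi_\beta)\cap V_{\nu(E_\beta)}\subseteq\Phi_{\beta'}. \]
So if $(q,\tau)\in I_\beta$, then $q$ forces that $\tau$ satisfies $\bigvee\Phi_{\beta'}$, and $(q,\tau)\notin I_{\beta'}$. The sets $I_{\beta(\alpha)}$, for $\alpha\in S$, are thus nonempty and pairwise disjoint. This injects $\Theta$ into $\mathcal P(I)$, a contradiction.

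Let $M$ be the last model. Then $\PP$ forces that every real satisfies the axioms of $M$. By Lemma~\ref{generic}, it forces $p[T_0^M]\cup p[T_1^M]=\R$. By goodness, $p[T_0^M]\subseteq A$ and $p[T_1^M]\subseteq\R\setminus A$ in $V$. So the projections are disjoint in $V$, and hence in every generic extension. Therefore $(T_0^M,T_1^M)$ is a $\PP$-complementing pair for $A$.
\end{proof}

\begin{cor}[$\ZFC$]\label{zfc}
Let $\lambda$ be an inaccessible limit of Woodin cardinals. Suppose $\square(\nu)$ fails for every regular $\nu\ge\lambda$, as it does under $\mathsf{PFA}$. Then every ${<}\lambda$-uB set is uB.
\end{cor}

\begin{proof}
Such a set is uB in $V_\lambda$, so it has a $\lambda$-iterable system by Proposition~\ref{capture}. Proposition~\ref{transfer} used only the conclusions of Lemma~\ref{basic}(a) and Theorem~\ref{D}. Both hold here, since the existence of threads on $\nu$ follows from their existence on $\cf(\nu)$.
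\end{proof}

\section{Proof of Theorem \ref{B}}

We use Woodin's collapse iteration \cite[Theorem 226]{W}. See \cite{ABL} for an account that includes the preservation and homogeneity properties.

\begin{fact}[$\ZF$; Woodin]\label{choice}
Let $\kappa$ be supercompact. There is an iteration $\langle\QQ_\alpha:\alpha\le\kappa\rangle$, with $\QQ_\alpha\in V_\kappa$ for $\alpha<\kappa$, such that for every $\QQ_\kappa$-generic $G$:
\begin{enumerate}
\item[(a)] $V[G]_\kappa=\bigcup_{\alpha<\kappa}V[G_\alpha]_\kappa$, and this is a model of $\ZFC$;
\item[(b)] supercompact cardinals below $\kappa$ remain supercompact in $V[G]_\kappa$;
\item[(c)] for unboundedly many $\alpha<\kappa$, $V[G]$ is an extension of $V[G_\alpha]$ by a weakly homogeneous forcing.
\end{enumerate}
\end{fact}

Let $\lambda$ be the least rank-Berkeley cardinal, and take $k$ and $\kappa$ as in Lemma~\ref{basic}(c). Apply Fact~\ref{choice} in $V_\lambda$, and let $G$ be generic over $V$. Then $V^*=V[G]_\kappa$ is a model of $\ZFC$ with a proper class of Woodin cardinals. Choose $\alpha$ as in (c) so large that, with $h=G_\alpha$, the models $V[h]$ and $V^*$ have the same $V_{\omega+2}$. If $V_\lambda$ satisfies Choice, we instead take $G$ and $h$ trivial and $V^*=V_\kappa$.

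In $V[h]$, $\lambda$ is still rank-Berkeley. The embedding $k$ lifts to $V[h]_\lambda$, so $V[h]_\kappa\prec V[h]_\lambda$. Let $\Gamma$ be the collection of uB sets of $V^*$.

\begin{lemma}\label{same}
For $A\subseteq\R$ in $V[h]$, the following are equivalent: $A$ is ${<}\lambda$-uB in $V[h]$; $A\in\Gamma$; $A$ is uB in $V[h]$.
\end{lemma}

\begin{proof}
Suppose $A$ is ${<}\lambda$-uB in $V[h]$, and let $\gamma<\kappa$. Choose $\beta\in[\alpha,\kappa)$ with $V^*_{\gamma+\omega}\in V[G_\beta]$. In $V[h]$ take a pair for $A$ that is complementing for $(\QQ_\beta/h)\times\Col(\omega,\gamma)$. Keep only those ordinals which some condition forces to occur at a given position on the leftmost branch associated with some name for a real. The restricted pair is still complementing. The set of ordinals kept is an image of an element of $V[h]_\kappa$, so after collapsing it the pair lies in $V[h]_\kappa$. The pair is $\Col(\omega,\gamma)$-complementing in $V[G_\beta]$, and hence in $V^*$. So $A\in\Gamma$.

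Now suppose $A\in\Gamma$. By Proposition~\ref{capture}, $V^*$ has a system $\N$ for $A$ that is iterable for all its trees. We have $\N\in V[h]$, and goodness is absolute between $V[h]$ and $V^*$ because they have the same reals. A good $\T\in V[h]$ of limit length ${<}\kappa$ belongs to $V^*$. Its unique good branch is definable in $V[G]$ from $\T$ and $\N$, so it lies in $V[h]$ by homogeneity. Thus $\N$ is $\kappa$-iterable in $V[h]$. Since $V[h]_\kappa\prec V[h]_\lambda$, it is $\lambda$-iterable there. By Proposition~\ref{transfer}, $A$ is uB in $V[h]$.

The remaining implication is trivial.
\end{proof}

\begin{lemma}\label{proj}
If $B\in\Gamma$ and $H$ is set-generic over $V[h]$, then
\[ (V[h]_{\omega+1},\in,B)\prec(V[h][H]_{\omega+1},\in,B_H). \]
\end{lemma}

\begin{proof}
We check that the usual argument needs no choice. By Fact~\ref{ub}, $\Gamma$ is closed under projective definitions and has the uniformization property. The map $B\mapsto B_H$ commutes with Boolean operations and recursive substitutions. Indeed, a failure would give a branch through a tree built from finitely many complementing pairs, and that tree would already have a branch in $V[h]$. For the same reason $\exists^\R(B_H)\subseteq(\exists^\R B)_H$.

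For the reverse inclusion, let $F\in\Gamma$ uniformize $B$, and let $R(x,s)$ mean that $x\in\mathrm{dom}(F)$ and $s\subseteq F(x)$. Two statements hold in $V[h]$:
\begin{itemize}
\item for $x\in\exists^\R B$, the sequences $s$ with $R(x,s)$ are exactly the initial segments of one real;
\item if $R(x,y\rest n)$ for all $n$, then $B(x,y)$.
\end{itemize}
Each asserts the wellfoundedness of a tree built from complementing pairs for $\exists^\R B$, $R$ and $B$. So each holds of the extended sets, and $(\exists^\R B)_H\subseteq\exists^\R(B_H)$. The lemma follows by induction on formulas.
\end{proof}

To finish, let $A\in\Gamma$, and let $B\in\Gamma$ be $A^\#$ as computed in $V^*$. The standard characterization of $A^\#$ is first-order over $(V_{\omega+1},\in,A,B)$. It says that $B$ is a remarkable Ehrenfeucht--Mostowski blueprint for $L(A,\R)$ with the witness condition, and that countably many reals and countably many wellordered indiscernibles always generate a wellfounded term structure. By Lemma~\ref{proj}, $(A_H,B_H)$ has these properties in every extension $V[h][H]$.

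Since $\mathsf{DC}$ may fail there, we verify full wellfoundedness separately. Given an ordinal $\xi$, let $g$ collapse $\xi$ and $\R^{V[h][H]}$ to be countable. The term model of $B_H$ with $\xi$ indiscernibles is a countably generated part of a term model of $B_{H*g}$. So it is wellfounded.

Hence $B_H=(A_H)^\#$ for every $H$, including trivial $H$. The inclusion $B\subseteq B_H$ gives the required elementary embedding, defined term by term. Both models satisfy $\AD^+$ because $B$ says so, by Fact~\ref{ub}(b).

Thus $V[h]$ satisfies the conclusion of Theorem~\ref{B}. Let $\PP$ be $\QQ_\alpha$ below a condition forcing this. \qed

\section{Proof of Theorem \ref{A}}

We use two standard facts about $M_\omega^\#$.

First, by comparison there is at most one $(0,\Ord)$-iterable premouse of the form of $M_\omega^\#(X)$, and it has at most one $(0,\Ord)$-strategy. As for $M_n^\#(X)$ in \cite[\S3]{S1}, this holds in $\ZF$.

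Second, assume $\ZFC$ and a proper class of Woodin cardinals. Then $M_\omega^\#(X)$ exists and is fully iterable for all transitive $X$ (see \cite[\S\S6--7]{St2}). Moreover, the following set $C$ is uB: the set of codes for triples $(X,M_\omega^\#(X),\T)$, where $X$ is countable and $\T$ is a countable tree by the unique strategy. Indeed, the strategy of $M_\omega^\#$ is uB (see \cite[\S7.2]{S3}). The set $C$ is projective in that strategy, since $M_\omega^\#(X)$ and its strategy are obtained from an iterate of $M_\omega^\#$ over which $X$ is generic at the least Woodin cardinal.

\begin{proof}[Proof of (1)]
Take $C$ as computed in $V^*$. By Lemma~\ref{same} it is uB in $V[h]$. The following statement is first-order over $(V_{\omega+1},\in,C)$:
\begin{enumerate}
\item[($\dagger$)] Membership in $C$ depends only on the triple coded. To each countable transitive $X$, the set $C$ assigns exactly one premouse $M(X)$ of the form of $M_\omega^\#(X)$, together with a $(0,\omega_1)$-strategy for it.
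\end{enumerate}
By Lemma~\ref{proj}, ($\dagger$) holds of the extension of $C$ in every generic extension of $V[h]$. Shrinking $\PP$, we may assume that $\PP$ forces the existence of a uB set with this property.

Let $V_1$ be a generic extension of $V[h]$, and let $X\in V_1$ be transitive. Compute $M(X)$ after collapsing $X$. It is sound and projects to $X$, so it is canonically coded by a subset of $\omega\times X^{<\omega}$. By homogeneity it belongs to $V_1$. In the same way, the branch that $C$ assigns to a tree in $V_1$, after that tree is collapsed, belongs to $V_1$. The extensions of $C$ agree with each other, so these objects do not depend on the collapse. Hence $M_\omega^\#(X)$ exists and is $(0,\Ord)$-iterable in $V_1$. Further forcing preserves this mouse and extends its strategy.

Now let $H$ be set-generic over $V$, and let $X\in V[H]$ be transitive. Let $h$ and $h'$ be mutually $\PP$-generic over $V[H]$. The preceding paragraph applies to $V[H][h]$ and to $V[H][h']$. By uniqueness in $V[H][h][h']$, these two models have the same $M_\omega^\#(X)$, and their strategies agree on trees in $V[H]$. Since $h$ and $h'$ may contain any two prescribed conditions, the trivial condition decides the code of the mouse and the branch for each such tree. So the mouse belongs to $V[H]$ and is $(0,\Ord)$-iterable there. Comparing both models with an extension by $h$ also shows that further forcing over $V[H]$ preserves the mouse and extends its strategy.
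\end{proof}

\begin{proof}[Proof of (2) and (3)]
We follow Woodin's $\R$-genericity iteration \cite[\S7.2]{St2} and check that it needs no choice in $V'=V[H]$. Fix a real $x\in V'$, and let $\delta_0<\delta_1<\cdots$ be the Woodin cardinals of $M^0=M_\omega(x)$. Let $\langle x_n:n<\omega\rangle$ enumerate $\R^{V'}$ in a collapse extension $V'[g]$.

Given $M^n$, iterate it to $M^{n+1}$ so that $x_n$ is generic for the extender algebra at the image of $\delta_n$. For $n>0$, use only critical points above the image of $\delta_{n-1}$. The first $n+1$ of these iterations take place in $\HOD^{V'}_{(x,x_0,\dots,x_n)}$. This is a model of $\ZFC$ closed under the strategy, so they are countable there, and hence in $V'$. The concatenation of all the iterations is a normal tree by the strategy of $V'[g]$. So the direct limit $M^\infty$ is wellfounded.

Let $\delta_\infty$ be the supremum of the Woodin cardinals of $M^\infty$. We have three properties.
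\begin{itemize}
\item Each real of $V'$ is generic over $M^\infty$ for a poset of size less than $\delta_\infty$.
\item If $y,z\in\R^{V'}$, then $\R\cap M^\infty[y,z]\subseteq V'$. Indeed, if $x_n$ codes $(y,z)$, these are the reals of $M^{n+1}[x_n]$.
\item $\delta_\infty=\sup\{\omega_1^{M^\infty[y]}:y\in\R^{V'}\}$, since each Woodin cardinal of $M^\infty$ is countable in $V'$.
\end{itemize}
These properties imply that $\R^{V'}$ is the set of reals of a symmetric extension of $M^\infty$ by $\Col(\omega,{<}\delta_\infty)$; see \cite[\S3.1]{La}. By Woodin's derived model theorem \cite{St1}, $L(\R^{V'})\models\AD$.

By homogeneity and the elementarity of the iteration map, the theory of $x$ in $L(\R^{V'})$ is the one forced over $M_\omega(x)$ for $L(\R)$ of its symmetric collapse. If $x\in V$, then $M_\omega(x)$ does not depend on $H$, by the proof of (1). This proves (3).
\end{proof}

The proof of (1) used only uniqueness and the universal Baireness of $C$ in $V^*$. It applies equally to any other operator $X\mapsto M(X)$ with these two properties whose values are sound mice projecting to $X$.

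Two questions remain open here. Can the forcing in Theorem~\ref{B} be omitted when Choice fails in $V_\lambda$? Does its conclusion (2) hold for the new universally Baire sets that appear after forcing above $\lambda$?

\begin{thebibliography}{99}
\bibitem{ABL} J.~P. Aguilera, J. Bagaria and P. L\"ucke, \emph{Large cardinals, structural reflection, and the HOD Conjecture}, arXiv:2411.11568.
\bibitem{G1} G. Goldberg, \emph{Even ordinals and the Kunen inconsistency}, arXiv:2006.01084.
\bibitem{G2} G. Goldberg, \emph{Measurable cardinals and choiceless axioms}, arXiv:2106.05916.
\bibitem{LRZ} C. Lambie-Hanson, A. Rinot and J. Zhang, \emph{Squares, ultrafilters and forcing axioms}, preprint, 2023.
\bibitem{La} P.~B. Larson, \emph{The Stationary Tower}, University Lecture Series 32, American Mathematical Society, 2004.
\bibitem{MS} D.~A. Martin and J.~R. Steel, \emph{Iteration trees}, J. Amer. Math. Soc. 7 (1994), 1--73.
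\bibitem{S1} F. Schlutzenberg, \emph{Mice with Woodin cardinals from a Reinhardt}, arXiv:2402.04065.
\bibitem{S2} F. Schlutzenberg, \emph{On the consistency of ZF with an elementary embedding from $V_{\lambda+2}$ into $V_{\lambda+2}$}, arXiv:2006.01077.
\bibitem{S3} F. Schlutzenberg, \emph{Iterability for (transfinite) stacks}, arXiv:1811.03880.
\bibitem{St1} J.~R. Steel, \emph{The derived model theorem}, in Logic Colloquium 2006, Cambridge University Press, 2009.
\bibitem{St2} J.~R. Steel, \emph{An outline of inner model theory}, in Handbook of Set Theory, Springer, 2010.
\bibitem{To} S. Todorcevic, \emph{Walks on Ordinals and Their Characteristics}, Birkh\"auser, 2007.
\bibitem{TW} N. Trang and T.~M. Wilson, \emph{Determinacy from strong compactness of $\omega_1$}, arXiv:1609.05411.
\bibitem{W} W.~H. Woodin, \emph{Suitable extender models I}, J. Math. Log. 10 (2010), 101--339.
\end{thebibliography}

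\end{document}
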